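# Clique minors in $t$-connected graphs of large tree-width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all $t\ge5$, every $t$-connected graph of sufficiently large tree-width either has a $K_t$ minor or becomes planar when $t-5$ of its vertices are deleted. This is the large tree-width case of a conjecture of Thomas, for which proofs were available only for $t\le7$. Neither the number $t-5$ nor, for $t\ge6$, the connectivity $t$ can be lowered.

## 1. Introduction

A graph is *$k$-apex* if it can be made planar by deleting at most $k$ vertices. No $(t-5)$-apex graph has a $K_t$ minor. For $t=5$ the converse holds for 4-connected graphs, by Wagner's theorem, and Jørgensen [8] conjectured it for $t=6$ and 6-connected graphs. For large $t$, small dense graphs spoil such a statement [20]. Thomas conjectured that size is the only obstacle: every sufficiently large $t$-connected graph with no $K_t$ minor should be $(t-5)$-apex.

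Böhme, Kawarabayashi, Maharry and Mohar [1] showed that connectivity linear in $t$ forces a $K_t$ minor in large graphs. Diestel, Kawarabayashi and Wollan [4] proved that connectivity $k(t-3)+14t+14$ forces $k$ disjoint $K_t$ minors in graphs of large tree-width, which is the main step in their Erdős–Pósa theorem. Thomas's conjecture was proved for $t=6$ by Kawarabayashi, Norin, Thomas and Wollan [9, 10], and recently for $t=7$ by Erginsoy [6]. Both proofs treat bounded and large tree-width separately. Norin and Thomas announced a proof for all $t$ around 2010 (see [6, 10]), but it has not appeared.

We settle the case of large tree-width for every $t$.

**Theorem 1.1.** *For every $t\ge5$ there is an integer $w$ such that every $t$-connected graph of tree-width at least $w$ either has a $K_t$ minor or is $(t-5)$-apex.*

Thus, among $t$-connected graphs of large tree-width, those with no $K_t$ minor are precisely the $(t-5)$-apex graphs. In particular they are $(t-1)$-colourable and have a vertex of degree $t$. For $k=1$, the connectivity $15t+11$ in [4] can therefore be replaced by $t+1$. We do not settle Thomas's conjecture for bounded tree-width.

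The proof has two main new steps. The first is an exact estimate of how much a vortex can contribute to the degrees along its boundary. Once this estimate holds, Euler's formula leaves only a triangular lattice with boundedly many defects. The second step is that a spherical such lattice needs at least three defects, which replaces the long analysis of a single society in [10].

Several of our techniques are borrowed. Homogeneous linear decompositions and their bridge graphs come from [2, 9]. Moving tokens on a bridge graph, and covering essential vertices by nested separations, come from [7]; see also [11, 21]. Maximizing a bridge is an idea of Tutte, and the use of Euler's formula to find a busy vortex follows [1, 4]. The $K_6$ minor in a grid with two crosses, and the exceptional triangle in Section 9, appear in [10].

Graphs are finite and simple, and our terminology follows [3]. For walls, their perimeters, corners and boundary cycles, see [4, 10]. The *compass* of a wall $W$ in $G$ is induced by its perimeter $C$ and the component of $G-C$ containing the rest of $W$. A *society* is a graph with a cyclically ordered set $\Omega$ of its vertices. A *cross* in it is a pair of disjoint paths whose ends alternate in $\Omega$. It is *rural* if it can be drawn in a disc with $\Omega$ on the boundary, in order.

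Section 2 splits Theorem 1.1 into two cases, and Section 3 collects the tools. The first case is proved in Section 4 and the second in Sections 5–9. Section 10 shows that the bounds are tight.

## 2. Proof of Theorem 1.1

By Wagner's theorem we may fix $t\ge6$. A *counterexample* is a $t$-connected graph that has no $K_t$ minor and is not $(t-5)$-apex. Let $J_m$ be the complete join of $K_{t-5}$ and the $m\times m$ grid.

**Theorem 2.1.** *There is an $m$ such that no counterexample has a $J_m$ minor.*

**Theorem 2.2.** *For every $m$ there is a $w$ such that every counterexample of tree-width at least $w$ has a $J_m$ minor.*

**Proof of Theorem 1.1, assuming Theorems 2.1 and 2.2.** Take $m$ from the first theorem and $w$ from the second. No counterexample has tree-width at least $w$. $\square$

From now on $G$ is a counterexample. In the proof of Theorem 2.2, *bounded* and $O(1)$ refer to bounds depending only on $t$ and $m$. A *large* tree-width or wall exceeds any such bound that we need, by the choice of $w$.

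## 3. The excluded minor theorem and other tools

We use two forms of the two paths theorem. The first is from [19]. The second is from [15], as stated in [10, Theorem 3.1].

**Theorem 3.1.** *Let $(H,\Omega)$ be a society with no cross.*

(a) *If $|\Omega|=4$, there are disjoint, pairwise non-adjacent sets $X_i\subseteq V(H)\setminus\Omega$ with $|N(X_i)|\le3$ such that the society becomes rural when every $X_i$ is deleted and every $N(X_i)$ is made complete.*

(b) *Suppose that for every $X\subseteq V(H)\setminus\Omega$ with $|N(X)|\le3$, the graph $H[X\cup N(X)]$ can be drawn in a disc with $N(X)$ on the boundary. Then $(H,\Omega)$ is rural.*

**Theorem 3.2** (Flat wall theorem [17]). *There is an $a=a(t)$ such that for every $r$ the following holds. If $G$ has no $K_t$ minor and $W$ is a sufficiently large wall in $G$, then there are a set $A$ of at most $a$ vertices and an $r$-subwall of $W$ in $G-A$ whose compass in $G-A$ has no cross on the four corners.*

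The next statement is the form of the excluded minor theorem due to Dvořák and Thomas [5, Theorem 12], applied to the $(t-5)$-apex graph $J_m$.

**Theorem 3.3.** *There is a bounded $\alpha$ with the following property. If $G$ is $t$-connected, has large tree-width and has no $J_m$ minor, then there are a graph $G^*$ and sets $Z\subseteq A\subseteq V(G^*)\subseteq V(G)$, with $|Z|\le t-6$ and $|A|\le\alpha$, such that:*

1. *$G^*$ contains $G[V(G^*)]$, and the neighbourhood of each component of $G-V(G^*)$ is complete in $G^*$.*
2. *$G^*-A$ is the union of a graph $G_0$ and at most $\alpha$ disjoint vortices. The graph $G_0$ is drawn in a surface $\Sigma$ of Euler genus at most $\alpha$ with one boundary circle, or* cuff, *for each vortex. A vortex meets $G_0$ in its* society vertices *$w_1,w_2,\dots$, which are the points of $G_0$ on its cuff, in order. It has a path-decomposition $(X_1,X_2,\dots)$ with $w_i\in X_i$ and $|X_i|\le\alpha$.*
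3. *Every other vertex of $G_0$, called* plain, *has the same neighbours in $G$ as in $G^*$, and they all lie in $V(G_0)\cup Z$.*
4. *$G_0$ contains a large wall drawn in a disc in $\Sigma$.*

Here $G^*$ is a piece of large tree-width in their decomposition, and $Z$ is its set of major apices. Property 3 is the observation following their theorem: a clique containing a plain vertex has at most $3+|Z|<t$ vertices, so no sum is taken along it. Property 4 follows from [5, Lemmas 7, 8 and 10]. Note that plain vertices have degree at least 6 in $G_0$.

**Theorem 3.4** ([14]). *If a graph $H$ embeds in a closed surface other than the sphere, then every graph embedded in that surface with sufficiently large face-width has an $H$ minor.*

Let $\Pi$ be a connected graph drawn in the sphere, with a tangle. For each set $X$ smaller than the order of the tangle, the tangle selects a *large component* of $\Pi-X$. A vertex set $T$ is *free* if it does not lie in the small side of a separation of order less than $|T|$. Two faces are *$\theta$-close* if, for some set $X$ of fewer than $\theta$ vertices, both faces and $X$ lie in one face of the large component of $\Pi-X$.

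**Theorem 3.5** ([16, (3.2)]; see also [12]). *For every $b$ there is a $\theta$ with the following property. Let the tangle have order at least $\theta$. Let $\Delta_1,\dots,\Delta_k$ be disjoint closed discs, where $\Delta_i$ meets $\Pi$ in a non-empty free set $T_i$ of vertices on its boundary and otherwise lies in a face $f_i$. Assume that $\sum|T_i|\le b$ and that no two $f_i$ are $\theta$-close. If disjoint trees drawn in the sphere meet the discs exactly in the classes of a partition of $\bigcup T_i$, then $\Pi$ has disjoint connected subgraphs meeting $\bigcup T_i$ exactly in these classes.*

The original statement asks that the faces have distance at least $\theta$ in the metric of the tangle. Faces at smaller distance are $\theta$-close: take for $X$ the vertices on a closed walk that witnesses their distance.

**Lemma 3.6.** *Let $P,Q$ be disjoint paths in a graph $S$ that stays planar when we add a vertex joined to all of $P$ and a vertex joined to all of $Q$. Let $d_P$ be the sum of the degrees of the vertices of $P$ in $S-E(P)$, and define $d_Q$ likewise. If all but $b$ vertices outside $P\cup Q$ have degree at least 6, then*
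$$d_P+d_Q\le 2|P|+2|Q|+6b+4 .$$

**Proof.** Let $S$ have $i$ vertices and $e$ edges outside $P\cup Q$. Euler's formula for the enlarged graph gives $e\le|P|+|Q|+3i+2$, while $2e\ge d_P+d_Q+6(i-b)$. $\square$

The proof of Theorem 2.2 will run as follows. We remove a collar of bounded depth around the vortices. If the boundary of what remains is long, Euler's formula makes its vertices send, on average, at least two edges into the collar. Section 5 turns this into a long homogeneous *strand*. Tokens moving along the strand build a $K_t$ minor unless the strand branches very little (Section 6), and then it cannot supply these edges (Sections 7 and 8). So the boundary is bounded, and Section 9 deals with that case.

## 4. Twisting a flat grid

Let $Y\subseteq V(G)$. A *frame* is a model in $G-Y$ of the grid with 3 rows and $t+8$ columns. It is *twisted* if two disjoint paths of $G-Y$, internally disjoint from the frame, join its two pairs of opposite corners. It is *rooted* if one of the following holds:

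- $|Y|=t-5$ and each branch set of the middle row is adjacent to all of $Y$;
- $|Y|=t-4$ and each branch set of the first row is adjacent to all of $Y$.

**Lemma 4.1.** *No rooted frame in $G$ is twisted.*

**Proof.** Distribute the last six columns among five sets as follows:
$$\begin{matrix}a&c&c&e&e&b\\ a&b&c&d&e&a\\ b&b&d&d&a&a\end{matrix}$$
Give the rest of the first row to $a$ and the rest of the third row to $b$. The two twisting paths make $a$ and $b$ connected, and we obtain a $K_5$ minor.

If $|Y|=t-5$, let each vertex of $Y$ absorb an unused branch set of the middle row. If $|Y|=t-4$, discard $d$, reroute $a$ through the unused part of the middle row, and let each vertex of $Y$ absorb a freed branch set of the first row. Either way we have a $K_t$ minor. $\square$

The next lemma is a variant of a standard use of the two paths theorem; compare [17].

**Lemma 4.2.** *Let $G'$ be 4-connected, and let $F\subseteq G'$ be connected, with distinct vertices $s_1,\dots,s_4$. Let $C$ be a cycle in $G'-F$, and let $U$ be the component of $G'-C$ containing $F$. Assume the following.*

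1. *The union of $C$, $U$ and the edges between them has a plane drawing.*
2. *There are a set $Y_0$ of at most one vertex of $C$ and disjoint connected subgraphs $Q_1,\dots,Q_4$ of $U-F$ such that each $Q_i$ is adjacent to all of $Y_0$, and $Q_i\cup Y_0$ separates $F$ from $C$.*
3. *There are disjoint paths $L_1,\dots,L_4$ in $U$, each meeting every $Q_i$, with $L_j\cap F=\{s_j\}$.*

*If $H=G'-(V(F)\setminus\{s_1,\dots,s_4\})$ has no cross on $s_1,\dots,s_4$, then $G'$ has a plane drawing that agrees with the given one on $U$ and its incident edges.*

**Proof.** Apply Theorem 3.1(a) to $H$. The set $N(X_i)$ misses some $Q_h$ and some $L_j$. Their union is connected and contains $s_j$, so $X_i$ avoids $Q_h$, and hence also $Y_0$. By 4-connectivity each component of $X_i$ is adjacent to $F$. Thus $X_i\subseteq U$.

Add to the reduced graph a vertex $o$ joined to $s_1,\dots,s_4$. The result is planar and contains $G'-U$. Let $x\in C$ have a neighbour in $U$. Then $x$ can be joined through $U-F$ to $Q_1$, and from there along some $L_j$ to $s_j$. After the reductions, $x$ is still joined to $o$ by a path with interior in $U$. Hence $G'/U$ is a minor of a planar graph.

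In any plane drawing of $G'/U$, the edges at the contracted vertex occur in the cyclic order of their ends on $C$. The same holds when $U$ is contracted in the given drawing. So we can substitute the given drawing of $U$ for that vertex. $\square$

**Proof of Theorem 2.1.** Let $G$ have a $J_m$ minor, with branch sets $B_1,\dots,B_{t-5}$ for the clique. The model of the grid contains a wall that follows the pattern of the grid. Theorem 3.2 gives a set $A$ and a subwall $W_0$, as big as we like if $m$ is big enough.

Apply Theorem 3.1(a) to the compass of $W_0$ in $G-A$. We consider only subwalls $W$ that avoid the perimeter of $W_0$. Each $N(X_i)$ is complete in the reduced plane graph, so the perimeter of $W$ separates the rest of $W$ from $W_0-W$ in $G-A$.

Let $Y(W)$ be the set of vertices of $A$ with a neighbour in the compass of $W$. This set can only shrink when we pass to a subwall. After doing so at most $|A|$ times, we find a subwall $W_1$ all of whose subwalls $W$ of some much smaller size $r$ satisfy $Y(W)=Y(W_1)=:Y$. We may require that $r\gg|A|$.

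For such a $W$, some branch set of the grid inside $W$ avoids $A$, and so does one in $W_0$ outside $W$. Each $B_j$ is adjacent to both and avoids the perimeter of $W$, so it meets $Y(W)$. Hence $|Y|\ge t-5$.

Contracting disjoint compasses gives a big grid minor whose branch sets are all adjacent to all of $Y$. If $|Y|\ge t-4$, this yields a $K_t$ minor. So $|Y|=t-5$, and $G'=G-Y$ is 5-connected.

Obtain $W_2$ from $W_1$ by removing five boundary cycles. Suppose that a component $X$ of some $X_i$ meets the compass of $W_2$. As $X$ has at least five neighbours in $G'$, it must reach the perimeter of $W_1$, and so it meets all five cycles. One of them avoids $N(X_i)$ and hence lies in $X_i$. But four disjoint paths join this cycle to the corners of $W_0$, a contradiction. So the compass of $W_2$ is planar.

Choose a rooted frame $F$ deep inside $W_2$. Apply Lemma 4.2 with $Y_0=\emptyset$, with the perimeter of $W_2$ as $C$, and with the next four boundary cycles as the $Q_i$. Either $F$ is twisted or $G-Y$ is planar. Both are impossible. $\square$

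## 5. Finding a strand along a vortex

For the proof of Theorem 2.2, suppose that $G$ has large tree-width and no $J_m$ minor, and apply Theorem 3.3. Put $\ell=t+20$ and $\rho=2\alpha+\ell+3$.

A curve in $\Sigma$ is *normal* if it meets $G_0$ only in vertices. The *depth* of a vertex $v$ is the least number of vertices on a normal curve from $v$ to a cuff. The vertices of depth greater than $\rho$ induce a graph with a component $\Lambda$ of large tree-width, containing the centre of the wall. Let $L$ be the neighbourhood of $\Lambda$ in $G_0$. Its vertices have depth $\rho$. Sections 5–8 prove the following.

**Proposition 5.1.** *The set $L$ has bounded size.*

For each $v\in L$ choose a normal curve $\gamma_v$ with $\rho$ vertices from $v$ to a cuff. We can do this so that curves which meet stay together afterwards: in each face, draw a star towards a cuff point or a vertex of least depth.

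Remove a thin neighbourhood of $\Lambda$ from $\Sigma$. Each edge from $\Lambda$ to a vertex $v\in L$, followed by $\gamma_v$, gives an arc from the new boundary to a cuff. A small perturbation makes these arcs disjoint. As $\Lambda$ is connected, they lie in boundedly many surfaces, each of bounded genus and with boundedly many boundary circles. So they split into boundedly many families of parallel arcs, each spanning a *rectangle*. Splitting further, we may assume that the cuff side of each rectangle respects the linear order of the vortex.

In a rectangle, the arcs through a given vertex of $L$ are consecutive, because $\gamma_v$ has no vertex of depth $\rho$ other than $v$. Let $v_1,\dots,v_n$ be its vertices from $L$, in order. Draw a path $R=v_1\dots v_n$, the *rim*, along the side next to $\Lambda$, adding edges where necessary. By the connectivity of $G$, only $\Lambda$–$L$ edges lie between $R$ and $\Lambda$.

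For $v\in L$ put $\psi(v)=2-|N(v)\cap\Lambda|\le1$. Consider $\Lambda$, its edges to $L$, the rims, and for each rectangle a new vertex joined to its rim. This graph embeds in $\Sigma$, so
$$\|\Lambda\|+e(\Lambda,L)+2|L|\le3(|\Lambda|+|L|)+O(1).$$
Since the vertices of $\Lambda$ have degree at least 6 in $G_0$, it follows that
$$\sum_{v\in L}\psi(v)\ge-O(1).\tag{1}$$

For a rectangle put $\Phi(p)=\psi(v_1)+\dots+\psi(v_p)$. It will suffice to prove:
$$\text{\emph{non-decreasing subsequences of $\Phi$ have bounded length.}}\tag{2}$$
Indeed, $\Phi$ grows by at most 1 in each step, so (2) implies that it never rises by more than a bounded amount. By (1), $\Phi(n-1)-\Phi(1)$ is then bounded below in every rectangle. So $\Phi(1),\dots,\Phi(n-1)$ take boundedly many values, each boundedly often, and $n$ is bounded.

Fix a rectangle, and write $\gamma_p$ for $\gamma_{v_p}$. If $\gamma_p$ ends at $w_i$, or between $w_i$ and $w_{i+1}$, let $S_p$ consist of the vertices of $\gamma_p$ and of $X_i\cap X_{i+1}$.

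Take the part of $G^*-A$ that lies in the rectangle or in the bags along its cuff side. The sets $S_p$ cut it in linear order. By Theorem 3.3(1), each component of $G-V(G^*)$ attaches on only one side of each $S_p$. We thus obtain a subgraph of $G-A$ that is joined to the rest of $G-A$ only at $S_1$, $S_n$ and $R$, and in which $S_1,\dots,S_n$ are the separators of a chain of separations. Add the edges of $R$ to it, and write $H[p,q]$ for the part between $S_p$ and $S_q$. For $p<q$, let $\kappa(p,q)$ be the greatest number of disjoint $S_p$–$S_q$ paths in $H[p,q]$.

A normal curve from $R$ to the cuff contains at least $\rho-1$ plain vertices. Hence, by the planar form of Menger's theorem,
$$\rho-1\le\kappa(p,q)\le\rho+\alpha .$$

**Lemma 5.2.** *Given at least $\rho-1$ disjoint $S_p$–$S_q$ paths in $H[p,q]$, list those starting on $\gamma_p$ as $C_0,C_1,\dots$, in order from $v_p$. Then $C_0,\dots,C_\ell$ have only plain vertices.*

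**Proof.** Suppose that $C_j$, with $j\le\ell$, has a first society vertex $w_i$. Its segment up to $w_i$, together with $X_i\cap X_{i+1}$, separates the starting vertices of $C_{j+1},C_{j+2},\dots$ from $S_q$. So there are at most $\alpha$ such paths. But there are at least $\rho-1-\alpha-(\ell+1)>\alpha$. $\square$

Thus $C_0,\dots,C_\ell$ cross the rectangle, and each separates the earlier ones from all the remaining paths and from the vortex. In particular we may replace $C_0$ by the rim. Every minimum $S_p$–$S_q$ separator therefore has exactly one vertex $v_i$ on $R$. We call $i$ its *position*.

**Lemma 5.3.** *For every $N$ there is an $f$, depending only on $N$, $t$ and $\alpha$, with the following property. If $\Phi$ has a non-decreasing subsequence of length $f$, then some $H[p,q]$ has a chain of $N+1$ minimum $S_p$–$S_q$ separations whose positions $p_0<\dots<p_N$ satisfy $\Phi(p_0)\le\dots\le\Phi(p_N)$.*

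**Proof.** Suppose that there is no such chain. By downward induction on $k$ we find $f_k$ such that, whenever $\kappa(p,q)\ge k$, there is no non-decreasing subsequence of length $f_k$ in $[p,q]$. For $k>\rho+\alpha$ take $f_k=2$.

Let $\kappa(p,q)=k$. Cut $[p,q]$ greedily into consecutive intervals, each but the last being minimal with $\kappa=k$. In each of them, non-decreasing subsequences have at most $f_{k+1}$ terms, and so $\Phi$ rises by at most $f_{k+1}$. Choose a separation of order $k$ in every second interval, omitting the last. Let $b_1,b_2,\dots$ be the values of $\Phi$ at their positions. Then $b_{i+1}\le b_i+3f_{k+1}$.

A very long non-decreasing subsequence of $\Phi$, starting at $x$, meets many intervals. The first $b_i$ after $x$ is at most $\Phi(x)+3f_{k+1}$, and many later $b_i$ are at least $\Phi(x)-3f_{k+1}$. If one of them exceeds $\Phi(x)+3(N+2)f_{k+1}$, the successive maxima give the forbidden chain. If none does, many are equal, and these give the chain. $\square$

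Suppose that (2) fails. Take a very long chain as in Lemma 5.3, and label a maximum set of disjoint $S_p$–$S_q$ paths that includes the rim. Each separator of the chain has one vertex of each label.

A *linkage* between two of these separators is a set of disjoint paths joining them completely, one of which runs along $R$. Label its paths by their first vertices. A linkage induces a permutation of the labels. Two of its paths, or one of its paths and a vertex of $A$, are *joined* if some path connects them whose interior lies between the two separators and avoids the linkage.

For each pair of separators, record which labelled paths are trivial between them. Record also the set of all pairs (permutation, set of joined pairs) that arise from linkages between them. By Ramsey's theorem we may assume that we have $N+1$ separators for which all these records agree. Here $N$ is a sufficiently large constant depending on $t$ and $\alpha$. The graph between the first and the last separator is the *strand*. It consists of $N$ *bags*, and $R$ now denotes its part of the rim.

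The trivial paths and the vertices of $A$ are the *apices*. The other paths are the *tracks*. Two tracks, or a track and an apex, are *adjacent* if they are joined for some linkage. Linkages can be concatenated, so the permutations form a group and the following hold.

- **(S1)** The permutation of every linkage preserves adjacency.
- **(S2)** Some linkage through the strand has the identity permutation in every bag, and joins every adjacent pair in every bag.

For (S2), concatenate linkages of all possible kinds, following each by one with the inverse permutation. By homogeneity, the resulting record also occurs in a single bag.

Let $\Gamma$ be the component containing $R$ of the adjacency graph on the tracks. Let $H$ be the corresponding component of the strand minus the apices. A *hole* of a linkage is a component of $H$ minus its tracks. For a track or set of tracks $D$, let $z(D)$ be the number of apices adjacent to $D$. We write $\Omega(N)$ for a quantity that is at least $\varepsilon N$, where $\varepsilon>0$ depends only on $t$ and $\alpha$.

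Let $d(v)$ be the number of edges of the strand at $v\in R$ that are not on $R$. For an inner vertex of $R$ we have $|N(v)\cap\Lambda|+2+d(v)\ge6$, that is, $d(v)\ge2+\psi(v)$. As $\Phi(p_0)\le\Phi(p_N)$, this gives
$$\sum_{v\in R}d(v)\ge2|R|-5.\tag{3}$$
We shall contradict (3).

Every linkage in the strand extends to $S_p$ and $S_q$, so Lemma 5.2 applies to it. Write $C_0=R,C_1,\dots,C_\ell$ for the first labels. For $j<\ell$, the only paths adjacent to $C_j$ are $C_{j-1}$ and $C_{j+1}$.

**Lemma 5.4.** *All of $C_0,\dots,C_\ell$ are tracks in $\Gamma$.*

**Proof.** If not, then $\Gamma=C_0\dots C_j$ for some $j<\ell$, and $H$ is drawn between $R$ and $C_{j+1}$. Contract $C_{j+1}$ to a vertex $y$. Between $C_j$ and $C_{j+1}$, a separator of the chain has only its two vertices on these paths, so a curve through a face joins them. We can therefore join $y$ to $N+1$ vertices of $C_j$ and keep the drawing planar. Lemma 3.6 for $R$ and $y$ now gives $\sum_{v\in R}d(v)\le2|R|-N+O(1)$, contrary to (3). $\square$

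Consequently $z(C_j)\le|Z|\le t-6$ for $j<\ell$. Put $\Gamma'=\Gamma-\{C_0,\dots,C_{t+1}\}$, and call $C_{t+2}$ its *root*.

## 6. Moving tokens along the strand

We construct minors by moving through the strand with a linkage as in (S2). A *token* stands for a branch set that currently runs along a track, and no two tokens occupy the same track. The track $R$ is never used.

Each of the following moves takes one bag, and we leave an idle bag between moves.

- Create a token on an empty track, or delete one.
- Slide a token, or copy it, to an adjacent empty track.
- Let a token *touch* an adjacent token or apex, making their branch sets adjacent.
- Replace a token by a new one on the same track. These two then touch.

Any bounded number of moves is available. Since $\Gamma'$ is connected, unlabelled tokens can be slid to any positions in it. Call a graph *$h$-free* if it has at least $h+2$ vertices and $h$ labelled tokens can be slid from any placement to any other.

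**Lemma 6.1.** *If $\Gamma'$ has a vertex of degree $h+1\ge3$, or a 2-edge-connected subgraph on $h+1\ge3$ vertices, then $\Gamma'$ is $h$-free.*

**Proof.** It suffices to find an $h$-free subgraph. A star with $h+1$ leaves is one.

Now let $D$ be 2-edge-connected. It does not contain the root, so some $c\in D$ has a neighbour $p\notin D$. Build $D$ from a cycle through $c$ by adding ears, possibly closed ones. We show that at each stage $D'$, the graph $D'+p$ is $(|D'|-1)$-free.

On the cycle we can rotate the tokens, and we can exchange two consecutive ones at $c$ by using $p$. Now add an ear whose inner vertices all carry tokens, leaving $|D'|-1\ge2$ tokens in $D'+p$. By induction we can rearrange these at will. So we can let the last token of the ear enter $D'$, advance the others, and move any chosen token of $D'+p$ onto the ear. For a closed ear, use two neighbours in $D'$ of its end. These operations generate all permutations. $\square$

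**Lemma 6.2.** *Let $\Gamma'$ be $h$-free, where $2\le h\le t$, and let $Y$ be a set of apices adjacent to $\Gamma'$. Then $G$ has a complete minor of order $2h+2+|Y|$. It has one of order $2h+3+|Y|$ if some track of degree $h+1$ in $\Gamma'$ is adjacent to all of $Y$.*

**Proof.** First make the vertices of $Y$ pairwise adjacent. For each pair, send a single token from one to the other and add it to the branch set of the first.

For $i=1,\dots,h$, create a token $W_i$ on $C_i$ and slide a copy of it into $\Gamma'$. The originals stay on their tracks until the end. Let the copies touch each other and all of $Y$. Then *park* the copy of $W_h$ on $C_{t+1}$, and create a token $M_1$ in $\Gamma'$.

We now have $h$ *mobile* tokens in $\Gamma'$ and one parked token. Since $\Gamma'$ is $h$-free, every mobile token can touch all these tokens and all of $Y$. We let this happen now and after each of the following changes.

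1. For $i=1,\dots,h$, replace the copy of $W_i$ by $M_{i+1}$.
2. Exchange $M_1,M_2$ for two new tokens $M_{h+2},M_{h+3}$ that touch both of them.
3. For $i=1,\dots,h$, replace $M_{i+2}$ by a new token called $W_i$.

For step 2, note that $\Gamma'$ contains a claw. Put $M_1$ and $M_2$ on two of its leaves, and the other mobile tokens outside it. Create $M_{h+2}$ at the centre, let it touch both, and slide it to the third leaf. Create $M_{h+3}$ at the centre, let it touch both, and delete $M_1$ and $M_2$.

Finally delete $M_{h+3}$ and return the parked token to $\Gamma'$. For $i=h,\dots,1$, slide the new $W_i$ to $C_{i+1}$, unite it with the original on $C_i$, and delete both.

All the $M_j$ touch each other. The set $W_i$ touches $M_1,\dots,M_{i+1}$ by step 1, and $M_{i+2},\dots,M_{h+3}$ by step 3. All these $2h+3$ sets touch all of $Y$, except possibly $M_{h+1}$, which is parked throughout its life. This proves the first claim.

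For the second, let $P$ be the given track. While $M_{h+1}$ is parked, put the mobile tokens on the $h$ neighbours of $P$ that avoid a shortest path from $P$ to the root. Each vertex of $Y$ can then send a token along this path to touch $M_{h+1}$. $\square$

The *parts* of $\Gamma'$ are the components left when its bridges are deleted. Each part is a single track or is 2-edge-connected.

**Corollary 6.3.**

(a) *Every track $P\in\Gamma'$ has $z(P)\le t-4$.*

(b) *Every part $D$ has $2|D|+z(D)<t$.*

(c) *If $\Gamma'$ is not a path, every $P\in\Gamma'$ has $z(P)\le t-7$ and $2d_\Gamma(P)+2+z(P)\le t$.*

**Proof.** A track with $t-3$ adjacent apices forms, with a neighbouring track, the fan $F(t,t-3)$ of [4] as a minor. This fan has a $K_t$ minor. That proves (a), and (b) for single tracks.

The rest follows from Lemmas 6.1 and 6.2; note that an $h$-free graph with $h>t$ is $t$-free. For (b) take $h=|D|-1$. For (c) take $h=2$, and also $h=d_\Gamma(P)-1$ if $d_\Gamma(P)\ge3$. $\square$

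## 7. Optimizing the linkage

A track in a part $D$ is a *port* if it has a neighbour in $\Gamma-D$. An automorphism of $\Gamma$ that fixes every track outside $D$ also fixes the ports, since each outside neighbour has only one neighbour in $D$.

**Lemma 7.1.** *Any linkage through the strand can be rerouted, changing only the tracks of a given part $D$, so that the following hold.*

1. *Every hole attaches to a track outside $D$.*
2. *The vertices on the tracks of $D$ have closed real intervals such that, along each track, the intervals tile a common interval $I$. Adjacent vertices have intersecting intervals. No interior point of $I$ is an endpoint both for a port and for another track.*

**Proof.** Let $O$ be the set of vertices that can be reached in $H$ from the other tracks without meeting the tracks of $D$. Reroute $D$ within $H-O$ so as to make $O$ maximal, and put $H_D=H-O$.

Every vertex of $H_D$ with a neighbour in $O$ lies on every linkage of the ends of $D$ in $H_D$. By Menger's theorem it lies in the separator of some separation of $H_D$ of order $|D|$ between the first and the last ends of $D$.

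Take a maximal chain of such separations, with separators $T_0,\dots,T_s$. These separators cover all vertices with a neighbour in $O$. Indeed, a separation through an uncovered vertex could be uncrossed with the two members of the chain on either side of that vertex, which would extend the chain.

The set of vertices strictly between $T_i$ and $T_{i+1}$ therefore has at most $2|D|+z(D)<t$ neighbours in $G$, so it is empty. Hence $H_D$ has no vertices other than those on the tracks of $D$. This proves 1.

Give the interval $[i-\frac12,j+\frac12]$ to a vertex that lies in exactly $T_i,\dots,T_j$. Only the last assertion remains to be shown. Suppose that $T_i$ and $T_{i+1}$ differ on at least two tracks. On these tracks, draw an arc $P\to Q$ if the old vertex of $P$ is adjacent to the new vertex of $Q$. This digraph is strongly connected, since otherwise advancing only the tracks of a sink component would extend the chain.

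Each of these tracks thus lies on a directed cycle of length at least two. Rerouting along that cycle permutes only tracks of $D$, and moves the given one. By (S1), that track is not a port. $\square$

Apply Lemma 7.1 to all the parts in turn, starting from (S2). A hole that is created or enlarged at the step for $D$ attaches both to $D$ and outside $D$. The tracks to which a hole attaches are pairwise adjacent. So, in the end, every hole that attaches to $\Gamma'$ attaches to exactly two tracks, the ends of a bridge of $\Gamma$. The tracks of $\Gamma'$ are induced paths.

If all parts are single tracks, (S2) still holds. This is because each vertex released by a track ends up in a hole attached to that same track.

The *sheet* of a bridge $PQ$ of $\Gamma'$ consists of $P$, $Q$, the edges between them, and the holes attached to both, with their edges to $P\cup Q$.

**Lemma 7.2.** *The sheet $S$ of a bridge $PQ$ can be drawn in a rectangle with $P$ and $Q$ as opposite sides.*

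**Proof.** There is no cross on the four ends of $P$ and $Q$, since the transposition of $P$ and $Q$ is not an automorphism of $\Gamma$. We check the hypothesis of Theorem 3.1(b). That suffices, because every hole in $S$ attaches to both tracks and so will be drawn between them.

Let $X\neq\emptyset$ avoid the four ends and have at most three neighbours in $S$. By Corollary 6.3(a) and the connectivity of $G$, the set $X$ meets a track, say $P$. It then has two neighbours on $P$, and so it misses $Q$.

If all its neighbours lie on $P$, then $X\subseteq P$, since every hole in $S$ reaches $Q$. In that case there is nothing to show. Otherwise $N_S(X)=\{p,p',x\}$, where $x\notin P$ and $X\cap P$ is the interior of $pPp'$.

Obtain $S'$ from $S[X\cup\{p,p',x\}]$ by adding a vertex $a$, joined to those vertices of $X$ that have a neighbour in $H-S$. These all lie on $P$. We show that the society $(S';p,a,p',x)$ is rural.

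Suppose that it has a cross. Reroute $P$ along the $p$–$p'$ path. The $a$–$x$ path can be continued from $x$ to $Q$ outside $X$, and at its other end it leads to another neighbour of $P$ in $\Gamma$. So $PQ$ lies in a triangle of $\Gamma$, which is impossible.

Now let a non-empty set $X'\subseteq X$ have at most three neighbours in $S'$. By connectivity one of them is $a$. So $X'$ meets $P$, and its other two neighbours lie on $P$. As before this forces $X'\subseteq P$, and $X'$ with its neighbours induces a subgraph of a fan, which can be drawn as required. Thus Theorem 3.1(b) applies to $S'$, and hence to $S$. $\square$

## 8. Counting degrees in the strand

We first dispose of the strands that can occur in $(t-5)$-apex graphs.

**Lemma 8.1.** *Suppose that $\Gamma'$ is a path $C_{t+2}\dots C_s$. Then $z(C_i)\le t-6$ for all $i<s$. Moreover, the number of bags in which some vertex of $H$ has $t-4$ apex neighbours is bounded independently of $N$.*

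**Proof.** There are two cases to exclude.

(a) Some $C_i$ with $i<s$ is adjacent to a set $Y$ of $t-5$ apices. Then $i\ge\ell$. In the middle of the strand, $C_{i+1},C_i,C_{i-1}$ carry a rooted frame.

(b) Case (a) fails, but many bags contain a *full* vertex, that is, one with $t-4$ apex neighbours. Full vertices lie on $C_s$, and by Corollary 6.3(a) they all have the same set $Y$ of apex neighbours. There is a rooted frame whose first row lies on $C_s$.

Call an apex *extra* if it is adjacent to $\Gamma'$ but is not in $Y$. Suppose that an extra apex is adjacent to some $C_j$ with $t+2\le j<s$, or that two extra apices are adjacent to $C_s$. Then we can exchange two tokens once, by letting them step onto these apices.

In that situation, create tokens on $C_1$ and $C_2$ as in Lemma 6.2, and take their copies to the two left corners of the frame. Start two tokens from its right corners, exchange them, and unite them with the originals. This twists the frame, contrary to Lemma 4.1.

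So there is at most one extra apex $y$, and its neighbours on the tracks and sheets of $\Gamma'$ all lie on $C_s$. In case (b) there is none.

By Lemma 7.2 the sheets fit together into a plane strip, with $C_s$ on top. Let $F$ be the portion of this strip that lies in a long run of bags, between $C_{i+1}$ and $C_{i-1}$ in case (a), and between $C_s$ and $C_{s-3}$ in case (b). Choose the run so that $F$ contains a rooted frame having the four corners of $F$ as its corners. In case (b), let it also contain many full vertices in distinct bags.

Choose disjoint nested paths $Q_1,\dots,Q_6$ around $F$. The path $Q_j$ descends from $C_s$ on the left of $F$, follows the $j$th track below $F$, and returns to $C_s$ on the right. If $y$ exists, let the ends of each $Q_j$ be neighbours of $y$, and put $C=Q_5+y$ and $Y_0=\{y\}$. Otherwise let $C$ consist of $Q_5$, $Q_6$ and two subpaths of $C_s$, and put $Y_0=\emptyset$. The top and bottom tracks of $F$ provide the paths $L_j$ of Lemma 4.2.

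By Lemmas 4.1 and 4.2, $G'=G-Y$ is planar. In case (a) this is a contradiction.

In case (b), $G'$ is 4-connected, and the top path $P$ of $F$ lies on a facial cycle $C^*$ of $G'$. This cycle is induced and $G'-C^*$ is connected. Every $u\in Y$ has a neighbour $x_u$ in $G'-C^*$. Otherwise $G'+u$ would be planar, and $G$ would be $(t-5)$-apex.

An *arch* is a path in $F$ that meets $P$ exactly in its ends. With $P$ it bounds a disc. We can find $t$ triples of nested disjoint arches, lying side by side, in which each innermost arch spans $t$ full vertices. Choose a triple $A_1,A_2,A_3$, listed from the inside, such that the closed disc of $A_2$ contains no $x_u$. The interiors of $A_1$ and $A_2$ lie inside the disc of $A_3$, so they avoid $C^*$.

Let $X$ be $G'-C^*$ minus the open disc of $A_2$. It is connected and contains every $x_u$. Reroute $C^*$ along $A_1$, and cut the resulting cycle into three paths, each containing a full vertex outside the disc of $A_2$. These three paths and $X$ form a $K_4$ minor, and all four are adjacent to all of $Y$. Letting each vertex of $Y$ absorb a full vertex spanned by $A_1$, we obtain a $K_t$ minor. $\square$

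Any run of consecutive bags is again a strand satisfying (3). Pass to a long such run if necessary, and apply Section 7 again. By Corollary 6.3 and Lemma 8.1 we may now assume the following.

- Every $P\in\Gamma'$ that is not a leaf of $\Gamma$ has $2d_\Gamma(P)+2+z(P)\le t$.
- The vertices on a leaf of $\Gamma$ in $\Gamma'$ have at most $t-5$ apex neighbours each.

In particular, the hole vertices of a sheet have degree at least 6 in it.

Orient the bridges of $\Gamma$ away from $R$. Each part $D$ has one entering bridge, whose head is the *entry* of $D$. For a bridge $PQ$ of $\Gamma'$, let $d(P,Q)$ be the number of edges of its sheet that meet $P$ but do not lie on $P$.

For the bridge entering the root, we use in place of a sheet the plane graph $S_0$ formed by $C_0,\dots,C_{t+2}$ and the holes among them. Recall that every track has at least $N$ vertices, and that all but its two ends have all their neighbours in $H$ or among the apices, unless the track is $R$.

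**Lemma 8.2.** *If $P_0$ is the entry of a part $D$, with entering bridge $P^-P_0$, then*
$$d(P_0,P^-)\ge2|P_0|+\Omega(N).$$

**Proof.** We use induction from the parts furthest from $R$. If $D$ is a leaf of $\Gamma$, each inner vertex of $P_0$ sends at least $t-2-(t-5)=3$ edges into the sheet, and we are done.

In general, the induction hypothesis and Lemmas 7.2 and 3.6 show that every bridge $PQ$ leaving $D$ satisfies
$$d(P,Q)\le2|P|-\Omega(N).\tag{4}$$
If $D=\{P_0\}$ is not a leaf, the claim follows by summing the degrees along $P_0$ and using $2d_\Gamma(P_0)+2+z(P_0)\le t$.

Let $|D|\ge3$, and take the intervals from Lemma 7.1. A port $P$ and another track $Q\in D$ have no common interior endpoint. So there are at most $|P|+|Q|$ edges between them.

Let $a$ be the greatest number of intervals with disjoint interiors that belong to vertices on non-ports. Then $|Q|\le a$ for every non-port $Q$. Let $\mu$ be the maximum of $a$ and the orders of the ports.

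Consider a port $P\ne P_0$ with $\delta$ neighbours in $D$. At least one bridge leaves $D$ at $P$. Summing the degrees along $P$ and using (4), we get
$$t|P|-O(1)\le\bigl(2d_\Gamma(P)+2+z(P)\bigr)|P|+\delta(\mu-|P|)-\Omega(N).$$
Hence $|P|\le\mu-\Omega(N)$.

Suppose that $D$ has a non-port, so that $a\ge N$. Choose the $a$ intervals to be inclusion-minimal among those of vertices on non-ports. Let $I'$ be one of them that contains no end of $I$, and let $X$ be the set of all vertices on non-ports whose interval is $I'$.

By minimality, $X$ has at most two neighbours on each non-port. On a port, it has at most one more neighbour than that port has endpoints inside $I'$. Its only other neighbours are apices. Since $|N(X)|\ge t$, summing over $I'$ gives
$$t(a-2)\le\bigl(2|D|+z(D)\bigr)a+|D|(\mu-a)\le(t-1)a+|D|(\mu-a).$$
Hence $a\le\mu-\Omega(N)$ as well.

It follows that $|P_0|=\mu$, and that every other track of $D$ is shorter by $\Omega(N)$. Summing the degrees along $P_0$ now gives
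$$t|P_0|-O(1)\le\bigl(2d_\Gamma(P_0)+z(P_0)\bigr)|P_0|-\Omega(N)+d(P_0,P^-).$$
The bracket is at most $t-2$, which proves the lemma. $\square$

Apply Lemma 8.2 to the root, and Lemma 3.6 to the paths $R$ and $C_{t+2}$ in $S_0$. The other vertices of $S_0$ are plain, and only the ends of tracks among them can have degree less than 6 in $S_0$. So $\sum_{v\in R}d(v)\le2|R|-\Omega(N)$, contrary to (3). This proves (2), and with it Proposition 5.1.

## 9. Proof of Theorem 2.2

Put $G'=G-Z$, which is 6-connected. A *patch* is a connected subgraph $\Pi$ of $G'$ that has bounded genus, large tree-width and bounded boundary. Here the *boundary* $\partial\Pi$ is the set of vertices of $\Pi$ incident with an edge of $G'$ not in $\Pi$. By Proposition 5.1, $\Lambda$ with its edges to $L$ is a patch. We shall modify it a bounded number of times.

By Euler's formula, a patch has bounded maximum degree, and all but boundedly many of its vertices have degree exactly 6 in $G'$. Call these vertices *good*. Their existence forces $|Z|=t-6$, and each of them is adjacent to all of $Z$. Therefore:

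$(*)$ *$G'$ has no $K_6$ minor that has a good vertex in every branch set and avoids $t$ further good vertices.*

Embed $\Pi$ in a surface of least Euler genus, and suppose that this is not the sphere. Then $K_6$ embeds in it, and so does the graph obtained from $K_6$ by adding many pendant vertices at each vertex and many isolated vertices. By $(*)$ and Theorem 3.4, the face-width of $\Pi$ is bounded. Deleting the vertices on a short non-contractible curve leaves a patch of smaller Euler genus as a component. We may thus assume that $\Pi$ is drawn in the sphere.

Choose faces $f_1,\dots,f_k$ such that every boundary vertex is incident with one of them, and let $T_i$ be the set of boundary vertices on $f_i$. We may assume that no $T_i$ is empty. Draw a disc $\Delta_i$ in $f_i$ with $T_i$ on its boundary; this orders $T_i$ cyclically. Let $O$ be the graph obtained from $G'$ by deleting the edges of $\Pi$ and the vertices of $\Pi-\partial\Pi$.

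Give $\Pi$ the tangle of a large wall, and take $\theta$ from Theorem 3.5 for $b=|\partial\Pi|+2(t+18)$. Apply the first possible reduction from the following list, and start again.

1. If two faces $f_i,f_j$ are $\theta$-close, with witness $X$, pass to the large component of $\Pi-X$. This reduces $k$.
2. If $T_i$ is not free, take a separation of least order with $T_i$ in its small side. Within that side, disjoint paths join $T_i$ to all of the separator. Pass to the large component of the other side. The separator now lies on the face that contains $f_i$, so $k$ does not grow and $|\partial\Pi|$ falls.
3. If the components of $O$ meeting $T_i$ meet no other $T_j$ and contain no cross on $T_i$, draw them in $\Delta_i$, by Theorem 3.1(b), and add them to $\Pi$. This reduces $k$.

Each reduction yields a patch and lowers $(k,|\partial\Pi|)$ lexicographically, so the process stops after boundedly many steps. The sets $T_i$ are then disjoint.

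**Lemma 9.1.** $k\ge3$.

**Proof.** Suppose that $k\le2$. By Euler's formula $\partial\Pi\neq\emptyset$. Let $L_j$ be the set of vertices at distance $j$ from $\partial\Pi$ in $\Pi$, and put $V_j=\bigcup_{i\ge j}L_i$. Write $e(X)$ for the number of edges of $\Pi[X]$. Two faces of $\Pi[V_j]$ cover $L_j$; split $L_j$ accordingly into at most two classes.

Let $V_{j+1}\neq\emptyset$. Adding one vertex for each class of $L_{j+1}$, joined to that class, shows that
$$e(V_{j+1})\le3|V_{j+1}|-|L_{j+1}|.$$
In $\Pi[V_j]$, delete the edges inside $L_j$. Make each class of size at least 3 the rim of a new wheel, and each class of size 2 an edge. Euler's formula gives
$$e(V_j)-e(L_j)\le3|V_j|-2|L_j|.$$
The two left-hand sides add up to the degree sum of $V_{j+1}$, which is at least $6|V_{j+1}|$. Hence $|L_{j+1}|\le|L_j|$. So $\Pi$ has path-width less than $2|\partial\Pi|$, a contradiction. $\square$

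A *jump* is a path in $O$ with its ends in two different sets $T_i$. A *cross at $i$* is a cross of $O$ on $T_i$.

**Lemma 9.2.** *$O$ contains none of the following:*

- *two disjoint jumps;*
- *disjoint crosses at two different indices;*
- *a cross at $i$ and a disjoint jump with neither end in $T_i$.*

**Proof.** Draw the antiprism with 4-cycles $a_1\dots a_4$ and $b_1\dots b_4$, in which $b_i$ is adjacent to $a_i$ and $a_{i+1}$. Adding the diagonals of both 4-cycles and contracting $b_1b_3$ and $b_2b_4$ gives $K_6$.

A cross whose disc is placed in a square face supplies both diagonals of that square. A jump supplies $a_1a_3$ or $b_1b_3$, and the other diagonal of that square can then be drawn in its face. Two jumps may have ends on the same discs. This causes no difficulty, since $a_1,b_1$ share a face and so do $a_3,b_3$. In each case we obtain a drawing with at most 18 drawn edges.

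Choose $t+18$ disjoint subwalls, each big in terms of $\theta$, whose discs contain no $f_i$ and only good vertices. Take a central edge of each, and draw a disc through its two ends in an incident face. These two ends form a free set. The face is separated from the $f_i$ and from the other chosen faces by $\theta$ disjoint cycles of the wall, each meeting $\theta$ rows. Any set of fewer than $\theta$ vertices leaves one of these cycles in its large component. So no two of all these faces are $\theta$-close.

By a homeomorphism of the sphere, we can arrange that each drawn edge is interrupted by one of the new discs, and that the $\Delta_i$ lie where we placed them. The eight vertices, with their half-edges, become disjoint trees. Make all unused vertices on the discs singleton classes, and apply Theorem 3.5. Together with the chosen edges and the given paths in $O$, the resulting subgraphs contradict $(*)$. $\square$

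We now use Mader's theorem on disjoint $\mathcal S$-paths [13], in the form given in [18]. As there are no two disjoint jumps, $V(O)$ has a partition $U_0,U_1,\dots$ such that every jump avoiding $U_0$ uses an edge inside some $U_i$, and
$$|U_0|+\sum_{i\ge1}\lfloor|B_i|/2\rfloor\le1 .$$
Here $B_i$ is the set of vertices of $U_i$ that lie in $\partial\Pi$ or have a neighbour in $O$ outside $U_0\cup U_i$.

Suppose first that no single vertex meets all jumps. Then $U_0=\emptyset$, and some $B_i$ is a set $\{y_1,y_2,y_3\}$ that equals $U_i$, by connectivity. Every jump uses an edge of the triangle $y_1y_2y_3$, and for each $j$ some jump avoids $y_j$.

Delete the three edges of this triangle from $O$. No jump remains, and $y_1,y_2,y_3$ lie in components that meet three different sets $T_i$. Any remaining cross would be disjoint from one of the three jumps just mentioned, one with no end in its own set $T_i$. This contradicts Lemma 9.2, so there is no cross.

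A set of non-boundary vertices belonging to one of these societies has at most two further neighbours in $G'$. So Theorem 3.1(b) applies, and $G'$ minus three edges is planar. Thus $\|G'\|\le3|G'|-3$, which is impossible with minimum degree 6.

Hence some vertex $y$ meets all jumps. Let $O_i$ be the union of the components of $O-y$ that meet $T_i$. These graphs are disjoint, and their union is $O-y$. If no $O_i$ contains a cross at $i$, then $G'-y$ is planar by Theorem 3.1(b), and $G$ is $(t-5)$-apex. So we may assume that $O_1$ contains a cross at 1.

By Lemma 9.2, neither $O_2$ nor $O_3$ contains a cross. Since reduction 3 does not apply, for $i=2,3$ the vertex $y$ lies in $T_i$ or has a neighbour in $O_i$ along an edge of $O$. So there is a jump from $T_2$ to $T_3$ through $y$ that avoids $O_1$. This contradicts Lemma 9.2 and completes the proof of Theorem 2.2. $\square$

## 10. Tightness of the bounds

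Let $T$ be a 5-connected plane triangulation of large tree-width. Its join with $K_{t-5}$ is $t$-connected and has no $K_t$ minor. Deleting fewer than $t-5$ vertices leaves minimum degree at least 6, and hence a non-planar graph. So the number $t-5$ in Theorem 1.1 cannot be lowered.

For the connectivity, obtain $T'$ from $T$ by adding a triangle on three vertices at pairwise distance at least 4. This is the exceptional configuration from [10]. The graph $T'$ is 5-connected. It is not 1-apex, because for each vertex $v$ one of the new edges joins two vertices of the 3-connected graph $T-v$ that share no face.

Let $T''$ be the 1-apex graph obtained from $T$ by adding a vertex adjacent to the three chosen vertices. Suppose that $T'$ has a $K_6$ minor. If this minor needs at most two of the new edges, then $T''$ has a $K_6$ minor. Otherwise $T''$ has as a minor the graph obtained from $K_6$ by replacing a triangle with a claw. Neither of these two graphs is 1-apex. So $T'$ has no $K_6$ minor.

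For $t\ge6$, the join of $T'$ and $K_{t-6}$ is therefore $(t-1)$-connected, has large tree-width and has no $K_t$ minor. Delete any $t-5$ of its vertices. What remains is either $T'$ minus one vertex, or contains a large wall together with a vertex adjacent to all of it. In neither case is it planar. Thus Theorem 1.1 fails for $(t-1)$-connected graphs.
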